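# Transplanting Navier–Stokes singularities: small energy, dense blow-up data, and blow-up by large-scale stirring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a singularity of the three-dimensional Navier–Stokes equations, possibly forced and only locally defined, at which a Serrin integral diverges only logarithmically. No self-similarity is assumed. We prove that one of its blow-up limits can be reproduced exactly, to leading order, on $\mathbb R^3$, on the torus and in every smooth bounded domain. This can be done on top of any smooth datum and with any prescribed smooth force, including zero. One such singularity therefore implies that blow-up data are dense in the energy space. It also implies that a fluid at rest can be driven to a singularity by forcing only the Fourier modes $|k|\le2$.

## 1. Introduction

We study
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla P=f,\qquad \operatorname{div}u=0. \tag{NS}$$

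Robinson and Sadowski [RS] showed that regularity for a bounded set of periodic $H^1$ data can be verified numerically, provided the equations are regular; see also [MRS]. They pointed out two problems their method leaves open. Does small *energy* imply regularity? Can regularity on one ball of data imply regularity for all data? Both ask whether a singularity can be reproduced somewhere else. We prove that it can, when the singularity forms at the critical rate.

### Previous results

* Tao [T] proved implications between versions of the regularity problem, using a force to localise solutions. Robinson [R] and Ożański [Oz] transferred regularity of a fixed solution from $\mathbb R^3$ to large domains.
* Albritton and Barker [AB] proved that local Type I singularities exist if and only if nontrivial Type I ancient solutions exist. The finite-energy singular solutions they obtain carry a force.
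* OpenAI [O] constructed Type II blow-up with a smooth force; Lei and Ren [LR] simplified the proof. Cao, Chi and Nie [CCN] deduced that *forces* producing blow-up are dense in $L^1_tH^s_x$ for $s<1/2$. Constantin, Ignatova and Vicol [CIV] proved regularity in a related scenario when the force is analytic.
* As reported in [LR, §1.3], Alpöge and Buckmaster have announced unforced Type I blow-up from smooth data, through a backward discretely self-similar profile.

### Setting

Fix $3<p<\infty$ and put
$$\sigma=\frac12-\frac3{2p},\qquad q=\frac1\sigma>2 .$$
An unlabelled norm of a vector field is its spatial $L^p$ norm.

A *singularity* is a suitable weak solution of (NS) on $B_2\times(-1,0)$, with $f\in L^3$, that is unbounded in every neighbourhood of $(0,0)$. Here suitable means that $u\in L^\infty L^2\cap L^2H^1$, $P\in L^{3/2}$, and the local energy inequality holds. The lower and upper *rates* $\underline\Lambda(u)$, $\overline\Lambda(u)$ are the liminf and limsup, as $t\uparrow0$, of
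$$\frac1{|\log|t||}\int_{-1}^t\|u(s)\|_{L^p(B_2)}^q\,ds .$$
We also put $M(u)=\operatorname{ess\,limsup}_{t\uparrow 0}|t|^\sigma\|u(t)\|_{L^p(B_2)}\in[0,\infty]$. Our hypothesis is:

**(H)** *There is a singularity with $\underline\Lambda(u)<\infty$.*

Leray's lower bound $\|u(t)\|\ge c|t|^{-\sigma}$ shows that logarithmic divergence is the slowest possible in the Cauchy problem. A singularity obeying the Type I bound
$$|u(x,t)|\le \frac C{|x|+\sqrt{|t|}} \tag{1.1}$$
satisfies (H) for every $p$. This includes any nonzero backward discretely self-similar solution obeying (1.1). A singularity whose enstrophy grows at Leray's rate satisfies (H) with $p=6$. Since (H) is only an averaged condition along a sequence of times, it also allows $M(u)=\infty$.

Let $\Omega$ be $\mathbb R^3$, $\mathbb T^3=\mathbb R^3/(2\pi\mathbb Z)^3$, or a smooth bounded domain with the no-slip condition. Let $X(\Omega)$ be the solenoidal $L^p$ space. A *strong solution* is a mild solution in $C([0,T);X(\Omega))$. It is unique, and for smooth data it is the usual regular solution. Given $x_0\in\Omega$ and a compactly supported field $\varphi$, write $\varphi^L(x)=L\varphi(L(x-x_0))$.

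### Results

**Theorem 1 (transplantation).** *Let $u$ be a singularity with $\underline\Lambda(u)<\infty$, and let $0<\beta<\sigma/2$. There is an unforced strong solution $U$ on $\mathbb R^3\times(-\infty,0)$, a limit of rescalings of $u$, with the following properties.*

*(a) The limit $\Lambda=\lim_{t\uparrow0}|\log|t||^{-1}\int_{-1}^t\|U\|^q$ exists and lies in $(0,\infty)$. Moreover $\Lambda\le\overline\Lambda(u)$ and $\|U(t)\|\le M(u)|t|^{-\sigma}$.*

*(b) For every $\Omega$ and $x_0\in\Omega$ there are constants $\delta_0,L_0,C>0$, and a closed ball $\mathcal K$ in a finite-dimensional space of solenoidal $C_c^\infty(\mathbb R^3)$ fields, such that the following holds. Let $L\ge L_0$ and $T=L^{-2}$. Let $a\in X(\Omega)$ and $g\in L^\infty(0,T;L^p(\Omega))$ satisfy*
$$\|a\|+T\|g\|_{L^\infty L^p}\le\delta_0L^{2\sigma}. \tag{1.2}$$
*Then there is $\varphi=\varphi(a,g)\in\mathcal K$, continuous in $(a,g)$, such that the strong solution $v$ with datum $a+\varphi^L$ and force $g$ exists on $[0,T)$ and*
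$$\big\|v(t)-LU\big(L(\cdot-x_0),L^2t-1\big)\big\|_{L^p(\Omega)}\le CL^{2\sigma}(1-t/T)^{-\beta}. \tag{1.3}$$
*The solution $v$ is singular at $(x_0,T)$, with rate exactly $\Lambda$.*

On the torus, the norm in (1.3) is taken over the period cube centred at $x_0$. Every fixed pair $(a,g)$ satisfies (1.2) for large $L$. In particular the force can be removed and the domain changed without increasing the rate.

**Corollary 2.** *Assume* (H).

1. *Fix $\Omega$, $x_0$, a datum $a\in X(\Omega)$, a force $g\in L^\infty L^p$, and numbers $1\le r<3$, $s<1/2$, $\varepsilon>0$. There is a solenoidal $\psi\in C_c^\infty(B_\varepsilon(x_0))$ with $\|\psi\|_{L^r}+\|\psi\|_{H^s}<\varepsilon$ such that the solution with datum $a+\psi$ blows up before time $\varepsilon$.*
2. *On $\mathbb T^3$, the trigonometric polynomials that blow up without force are dense in solenoidal $L^2$.*
3. *Let $a$ be smooth and solenoidal on $\mathbb T^3$, and let $s<3/2-3/p$. The $H^s$ distance from $a$ to the smooth data that blow up without force at viscosity $\nu$ tends to zero as $\nu\to0$. For $p>6$ this includes the enstrophy norm.*

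The ranges in part 1 are sharp, since small data in $L^3$ or $H^{1/2}$ are globally regular when $g=0$.

Part 1 addresses both questions of [RS]. Under (H), small energy does not imply regularity. Equivalently, regularity for the smooth data in a single $L^2$ ball, however small, would exclude singularities of finite rate for all data, all forces and all domains.

**Theorem 3 (large-scale stirring).** *Assume* (H). *For every $T>0$ and $x_0\in\mathbb T^3$ there is a real force*
$$g(x,t)=\sum_{0<|k|\le2}g_k(t)e^{ik\cdot x},\qquad g_k\in C_c^\infty((0,T)),$$
*such that the solution starting from rest is smooth for $t<T$ and singular at $(x_0,T)$. Alternatively, the $g_k$ can be taken to be polynomials, so that $g$ is real analytic in space and time.*

**Scope.** We do not prove (H), and the Type II solution of [O] is not covered. I have not seen the details of the Alpöge–Buckmaster announcement, and no proof below uses it. If it is confirmed with the standard bound (1.1), then (H) holds for every $p$, and Corollary 2 and Theorem 3 become unconditional.

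**Method.** Truncating a self-similar profile by adjusting finitely many unstable modes is a known technique; see [MRRS], and [ABC] for gluing in the forward problem. A general singularity has no profile and no linearised spectrum. We replace the profile by a measure invariant under zooming, in the spirit of Furstenberg [F]. We replace the spectrum by Lyapunov exponents, as in Ruelle's stable manifold theory [Ru]. The proof of Theorem 3 adds the control method of [AS, Sh], in the scaling form of [GHM].

## 2. Preliminaries

Write $X=X(\mathbb R^3)$, and let $\mathbb P$ be the Leray projector. The kernel $K_t$ of $-e^{t\Delta}\mathbb P\operatorname{div}$ satisfies $|K_t(x)|\le C(|x|+\sqrt t)^{-4}$. By Young's inequality,
$$\big\||K_t|*|F|\big\|\le Ct^{\sigma-1}\|F\|_{p/2},\qquad \big\|(|x||K_t|)*|F|\big\|\le Ct^{\sigma-1/2}\|F\|_{p/2}. \tag{2.1}$$
Hence an unforced solution with norm $m$ at some time exists, with norm at most $2m$, for a further time $cm^{-q}$. Passing from the last time at level $m$ to the level $3m$ therefore contributes at least $c$ to $\int\|U\|^q$. It follows that
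$$\|U(t_2)\|\le 3\|U(t_1)\|\exp\Big(C\int_{t_1}^{t_2}\|U\|^q\Big)\qquad(t_1<t_2). \tag{2.2}$$

By the equivalence and uniqueness theorems of [FJR], together with (2.2), an unforced distributional solution in $L^q_{\rm loc}(I;L^p(\mathbb R^3))$ on an open interval $I$ is a strong solution there.

Since $|s|\ge t-s$ for $s<t<0$, we have
$$\int_{-1}^t(t-s)^{a-1}|s|^{-a'}ds\le\frac1{a-a'}\qquad(0\le a'<a,\ -1\le t<0). \tag{2.3}$$

**Lemma 4.** *Let $g,h\ge0$ be continuous on $[t_1,t_2]$, where $t_2-t_1\le1$. Suppose that, for a constant $H$,*
$$h(t)\le H+C\int_{t_1}^t(t-s)^{\sigma-1}g(s)h(s)\,ds .$$
*Put $A=\int g^q$. Then for $q<r<\infty$,*
$$\|h\|_{L^r}\le C_re^{C_rA}H,\qquad \sup h\le C(1+\sup g)e^{CA}H .$$

*Proof.* By the Hardy–Littlewood–Sobolev and Hölder inequalities, the integral over $s$ in a subinterval $J$ has $L^r$ norm at most $C_r\|g\|_{L^q(J)}\|h\|_{L^r(J)}$. Split $[t_1,t_2]$ into at most $1+C_r'A$ consecutive intervals $J_i$ with $C_r\|g\|_{L^q(J_i)}\le1/2$. The numbers $y_i=\|h\|_{L^r(J_i)}$ satisfy $y_i\le2H+\sum_{j<i}y_j$, which gives the first bound. The second follows from the first with $r=2q$, by Hölder's inequality in the hypothesis. ∎

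## 3. An invariant measure on blow-up limits

Let $\mathcal Y$ be the separable Fréchet space of fields on $\mathbb R^3\times(-\infty,0)$ that are square integrable on each set $B_j\times(-4^{j-1},0)$, $j\ge1$. Put
$$\theta U(x,t)=\tfrac12U(x/2,t/4),\qquad t_j=-4^{-j},\qquad I_j=[t_j,t_{j+1}],\qquad c(U)=\int_{I_0}\|U\|^q .$$
The map $\theta$ is a homeomorphism of $\mathcal Y$. The function $c$ is lower semicontinuous, and $c(\theta^jU)=\int_{I_j}\|U\|^q$.

Extend the singularity $u$ by zero, and set $u_n=\theta^nu$ and $c_n=c(u_n)$.

**Proposition 5.** *There is an ergodic $\theta$-invariant probability measure $\mu$ on $\mathcal Y$ such that*
$$0<\int c\,d\mu<\infty,\qquad \int c\,d\mu\le\overline\Lambda(u)\log4 .$$
*Almost every $U$ is a limit point of $(u_n)$ and an unforced strong solution on $(-\infty,0)$, with $\|U(t)\|\le M(u)|t|^{-\sigma}$.*

*Proof.* Absorbing a gradient into the pressure, we may assume $\operatorname{div}f=0$.

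**Step 1: good scales.** Since $\underline\Lambda(u)<\infty$, there are $A<\infty$ and arbitrarily large $N$ with $\sum_{j<5N}c_j\le AN$. We consider only these $N$. Call $n\in[0,N)$ *$m$-good* if
$$c_n+\dots+c_{n+k-1}\le mk\qquad(1\le k\le5N-n).$$
Working from left to right, cover the other indices by disjoint blocks on which the average exceeds $m$. This shows that at most $AN/m$ indices are not $m$-good.

**Step 2: a weighted energy estimate.** Similar weights are used in [FL]. Fix $b$ with $\max(2,3-6/p)<b<3$, and let $\omega=(1+|x|^2)^{-b/2}$. This is an $A_1$ weight and belongs to $L^{p/(p-2)}$.

Let $r=2^{-n}$, and let $P_n,f_n$ be the rescaled pressure and force. Take $\chi\in C_c^\infty(B_{3/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $\zeta=\chi(rx)^2\omega$ and
$$E=\int|u_n|^2\omega,\qquad D=\int|\nabla u_n|^2\zeta,\qquad G=\int_{B_{3/(2r)}}\big(|u_n|^3+|P_n|^{3/2}\big)\omega .$$
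Below, $o(1)$ denotes a quantity tending to zero as $n\to\infty$, uniformly in $N>n$. We claim that for $m$-good $n$,
$$\operatorname*{ess\,sup}_{(-1/4,0)}E+\int_{-1/4}^0(D+G)\le C_m\Big(\int_{I_0}E+o(1)\Big). \tag{3.1}$$

Since $\omega\le r^b$ for $|x|\ge1/r$, that region contributes $O(r^{b-1})$ to $E$ and $O(r^{b-2})$ to $\int_{-1}^0\int|u_n|^3\omega$. Also $\int_{-1}^0\int|f_n|^2=O(r)$, and $|\nabla\zeta|+|\Delta\zeta|\le C\omega$. The local energy inequality therefore gives, for almost all $-1<s<t<0$,
$$E(t)+2\int_s^tD\le E(s)+C\int_s^t(E+G)+o(1). \tag{3.2}$$

Write $P=\mathcal R_i\mathcal R_j(u^iu^j)+P'$, where the $\mathcal R_i$ are Riesz transforms. Then $P'$ is harmonic in $B_2$, so $P'\in L^{3/2}_tL^\infty(B_{3/2})$. Its contribution to $\int_{-1}^0G$ is at most $Cr\int_{B_{3/(2r)}}\omega=O(r^{b-2})$. The weighted Calderón–Zygmund inequality now gives
$$G\le C\int|u_n|^3\zeta+e_n(t),\qquad \int_{-1}^0e_n=o(1).$$

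Let $z=u_n\zeta^{1/2}$, so that $\|z\|_2^2\le E$ and $\|\nabla z\|_2^2\le C(D+E)$. For any $\eta>0$,
$$\int|u_n|^3\zeta\le\|u_n\|\,\|z\|_{2p/(p-1)}^2\le C\|u_n\|E^{1-\frac3{2p}}(D+E)^{\frac3{2p}}\le\eta D+C_\eta(1+\|u_n\|^2)E .$$
We use this bound for $t<t_*:=-4^{n-5N}$. Since $n$ is good, Hölder's inequality gives
$$\int_{-1}^{t_*}\|u_n\|^2\le\sum_{k\ge0}\big(m(k+1)\big)^{2/q}4^{-k(1-2/q)}\le C_m .$$
For $t>t_*$ we use $u\in L^4_tL^3_x$ instead:
$$\int_{t_*}^0\!\int|u_n|^3=4^n\int_{-4^{-5N}}^0\int|u|^3\le C4^{n-5N/4}\le C4^{-n/4}.$$
Insert these bounds in (3.2), apply Gronwall's lemma, and average over $s\in I_0$. This proves (3.1).

**Step 3: compactness and concentration.** For $m$-good $n$, Hölder's inequality gives $\int_{I_0}E\le Cm^{2/q}$. By (3.1), the equation and the Aubin–Lions lemma, the family
$$\{u_n:\ n\text{ is }m\text{-good for some }N\}$$
is precompact in $L^2(B_R\times(-1/4,0))$ for every $R$.

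The $\varepsilon$-regularity theorem [CKN] says that a suitable solution is bounded near the top centre of a cylinder if its velocity, pressure and force are small there in $L^3$, $L^{3/2}$ and $L^3$ respectively. The origin is singular and $f_n\to0$ in $L^3$. Hence $\int_{-1/4}^0G\ge\varepsilon_*>0$ for large $n$.

The region $|x|>R$ contributes at most $m^{2/q}\|\omega\|_{L^{p/(p-2)}(|x|>R)}$ to $\int_{I_0}E$. Thus (3.1) yields $R_m,\eta_m>0$ such that all large $m$-good $n$ satisfy
$$\int_{I_0}\int_{B_{R_m}}|u_n|^2\ge\eta_m. \tag{3.3}$$

**Step 4: the measure.** Let $\mu_N=N^{-1}\sum_{n<N}\delta_{u_n}$. Consider those $u_n$ such that, for every $j\ge1$, either $n<j$ or $n-j$ is $2^jm$-good for some $N$. By Step 3 and the identity $u_n=\theta^ju_{n-j}$, they form a precompact subset of $\mathcal Y$. By Step 1, this set has $\mu_N$-measure at least $1-A/m$.

So $(\mu_N)$ is tight, and a subsequence converges to an invariant probability measure $\bar\mu$ carried by the limit points of $(u_n)$. Lower semicontinuity gives
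$$\int c\,d\bar\mu\le\min\big(A,\overline\Lambda(u)\log4\big).$$
Condition (3.3) defines a closed set, which has $\bar\mu$-measure at least $1-A/m$. Hence $c>0$ almost everywhere.

Every limit point solves the unforced equations in distributions, and inherits the bound by $M(u)|t|^{-\sigma}$. Almost every limit point has $c(\theta^jU)<\infty$ for all $j\in\mathbb Z$, and so is a strong solution. Finally, choose an ergodic component $\mu$ that retains these almost sure properties and has $\int c\,d\mu\le\int c\,d\bar\mu$. ∎

## 4. Properties of a typical limit

Birkhoff's theorem gives Theorem 1(a) for $\mu$-almost every $U$, with $\Lambda=\int c\,d\mu/\log4$.

Put $c^*(U)=1+c(\theta^{-1}U)+c(U)$. This function is integrable, so $c^*(\theta^jU)=o(j)$ almost surely. Applying (2.2) from a time in $I_{-1}$ at which $\|U\|^q\le c(\theta^{-1}U)$, we find
$$\sup_{I_0}\|U\|\le e^{Cc^*(U)}. \tag{4.1}$$
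By scaling, almost every $U$ therefore satisfies
$$\|U(t)\|\le C_\varepsilon|t|^{-\sigma-\varepsilon}\qquad(-1\le t<0,\ \varepsilon>0). \tag{4.2}$$
Constants in bounds such as (4.2) may depend on $U$.

### 4.1 Localisation

**Lemma 6.** *Let $\psi(x)=\min(1,|x|)$. For almost every $U$ and every $\varepsilon>0$, we have $\|\psi U(t)\|\le C_\varepsilon|t|^{-\varepsilon}$ on $[-1,0)$.*

*Proof.* Fix $\alpha\in(\sigma,1/2)$, and put $h(t)=\|\psi U(t)\|$ and $g(t)=\|U(t)\|_{L^p(|x|>|t|^\alpha)}$.

Define $c_R$ in the same way as $c$, but with the norm of $L^p(|x|>R)$. For each $R$ and all large $j$, we have $\int_{I_j}g^q\le c_R(\theta^jU)$. By dominated convergence, $\int c_R\,d\mu\to0$ as $R\to\infty$. Birkhoff's theorem then gives
$$\int_{-1}^tg^q=o(|\log|t||). \tag{4.3}$$

Use $\psi(x)\le\psi(\xi)+|x-\xi|$ in the mild formulation. By (2.1),
$$h(t)\le\|U(-1)\|+C\int_{-1}^t(t-s)^{\sigma-1/2}\|U\|^2ds+C\int_{-1}^t(t-s)^{\sigma-1}\big(|s|^\alpha\|U\|^2+gh\big)ds .$$
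Since $\sigma<\alpha<1/2$, both terms containing $\|U\|^2$ are bounded, by (4.2) and (2.3). Lemma 4 and (4.3) give $\|h\|_{L^r(-1,t)}\le C_{r,\varepsilon}|t|^{-\varepsilon}$ for every finite $r$.

For $\varepsilon<\sigma$ and $s<t$, (4.2) gives $g(s)\le C|t|^{-2\varepsilon}(t-s)^{\varepsilon-\sigma}$. Taking $r>1/\varepsilon$, we obtain
$$h(t)\le C+C|t|^{-2\varepsilon}\int_{-1}^t(t-s)^{\varepsilon-1}h(s)\,ds\le C|t|^{-3\varepsilon}.\qquad∎$$

### 4.2 The linearised equation

Write $\mathcal BF(t)=\int_{-1}^tK_{t-s}*F(s)\,ds$. Let $\mathcal C$ be the space of bounded continuous maps from $[-1,0)$ to $L^p(\mathbb R^3;\mathbb R^3)$, with the supremum norm. Its elements need not be solenoidal.

**Proposition 7.** *For almost every $U$ there are a finite-dimensional space $Y\subset X$ and a linear map $h\mapsto(e,w)$ from $\mathcal C$ to $Y\times C([-1,0);L^p)$ such that*
$$w=e^{(t+1)\Delta}e+h+\mathcal B(U\otimes w+w\otimes U), \tag{4.4}$$
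$$\|e\|+\sup_t|t|^\beta\|w(t)\|\le C\|h\|_{\mathcal C}. \tag{4.5}$$

*Proof.* **Step 1: the cocycle.** Let $\Gamma a(x)=2^{-3/p}a(x/2)$, an isometry of $X$. For $a\in X$, solve
$$w=e^{(t+1)\Delta}a+\mathcal B(U\otimes w+w\otimes U)\quad\text{on }I_0,$$
and set $\mathcal T(U)a=\Gamma w(-1/4)$. By Lemma 4 and (4.1), $\log^+\|\mathcal T(U)\|\le Cc^*(U)$, which is integrable.

The operator $\mathcal T(U)$ depends continuously on $U|_{I_0}\in C(I_0;L^p)$. That separable Banach space injects continuously into $L^2_{\rm loc}$, so $\mathcal T$ is Borel measurable by the Lusin–Souslin theorem.

For $\tau>0$, the operator $w\mapsto K_\tau*(U(s)\otimes w+w\otimes U(s))$ is compact on $L^p$. To see this, approximate $K_\tau$ in $L^{p/(p-1)}$ and $U(s)$ in $L^p$ by continuous functions of compact support. With $\tau=-1/4-s$, these operators are norm continuous in $s<-1/4$ and have integrable norms. Approximating them by step functions of $s$ shows that $\mathcal T(U)$ is the contraction $\Gamma e^{3\Delta/4}$ plus a compact operator. The cocycle
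$$\mathcal T^n(U)=\mathcal T(\theta^{n-1}U)\cdots\mathcal T(U)$$
therefore has index of compactness at most $0$.

**Step 2: a dichotomy.** We use the semi-invertible Oseledets theorem [GQ, Theorem A and §2.2]. It applies to a measurable cocycle on a separable Banach space, over an invertible ergodic base, with $\log^+\|\mathcal T\|$ integrable. It says that the Lyapunov exponents above the index of compactness are isolated, and that they have finite-dimensional equivariant Oseledets spaces with tempered projections. A positive function $F$ is *tempered* if $\log F(\theta^jU)=o(j)$ almost surely.

Choose $\gamma\in(0,\beta\log4)$ that is not an exponent. We obtain an equivariant splitting $X=Y(U)\oplus V(U)$. The space $Y(U)$ is finite-dimensional, possibly zero, and carries the exponents above $\gamma$. The operator $\mathcal T(U)$ maps it bijectively onto $Y(\theta U)$. Vectors in $V(U)$ grow at rates below $\gamma$. The quantities
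$$F_1=\sup_{n\ge0}e^{-\gamma n}\|\mathcal T^n|_V\|,\qquad F_2=\sup_{n\ge0}e^{\gamma n}\|(\mathcal T^n|_Y)^{-1}\|$$
are finite almost surely. For $F_1$ this follows from uniform boundedness, and for $F_2$ from the finite-dimensional Oseledets theorem on $Y$. If $Y=0$, we omit $F_2$.

Both quantities are tempered, by a standard argument (compare [BD, Proposition 3.2]). Indeed,
$$F_1(U)\le\max(1,\|\mathcal T(U)\|)F_1(\theta U),\qquad F_2(\theta U)\le\max(1,\|\mathcal T(U)\|)F_2(U).$$
So $\log F_i\circ\theta-\log F_i$ has an integrable positive or negative part. By Birkhoff's theorem, $j^{-1}\log F_i(\theta^jU)$ converges almost surely in $[-\infty,\infty]$. By invariance it converges to $0$ in probability, so the limit is $0$.

Fix a typical $U$. By scaling, the linearised evolution from $t_j$ to $t_k$ is
$$W_{k,j}=\Gamma^{-k}\mathcal T^{k-j}(\theta^jU)\Gamma^j .$$
Conjugating the projections onto $Y(\theta^jU)$ by $\Gamma^j$ gives projections $\Pi_j$ that commute with this evolution. For every $\varepsilon>0$,
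$$\|W_{k,j}(1-\Pi_j)\|\le C_\varepsilon e^{\varepsilon j+\gamma(k-j)}\quad(k\ge j),\qquad \|W_{k,j}\Pi_j\|\le C_\varepsilon e^{\varepsilon j+\gamma(k-j)}\quad(0\le k<j). \tag{4.6}$$
For $k<j$, $W_{k,j}$ denotes the inverse evolution on the range of $\Pi_j$.

**Step 3: solving the equation.** We look for $w=h+z$. Then $z$ must solve the linearised equation with the additional stress $U\otimes h+h\otimes U$.

Let $z_j$ be the solution of that equation on $I_j$ with $z_j(t_j)=0$. By scaling, Lemma 4 and (4.1),
$$\sup_{I_j}\|z_j\|\le e^{Cc^*(\theta^jU)}\|h\|_{\mathcal C}\le C_\varepsilon e^{\varepsilon j}\|h\|_{\mathcal C}.$$
Put $d_{j+1}=z_j(t_{j+1})\in X$ and
$$a_k=\sum_{1\le j\le k}W_{k,j}(1-\Pi_j)d_j-\sum_{j>k}W_{k,j}\Pi_jd_j .$$
By (4.6) with $2\varepsilon<\gamma$, we have $\|a_k\|\le Ce^{\gamma k}\|h\|_{\mathcal C}$. Also $a_{k+1}=W_{k+1,k}a_k+d_{k+1}$, and $a_0\in Y:=Y(U)$.

On $I_k$, define $z$ to be $z_k$ plus the homogeneous linearised evolution of $a_k$. These pieces match at the endpoints, and
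$$\sup_{I_k}\|z\|\le C_\varepsilon e^{(\gamma+\varepsilon)k}\|h\|_{\mathcal C}.$$
Since $\gamma<\beta\log4$, this proves (4.4) and (4.5) with $e=a_0$. ∎

## 5. Proof of Theorem 1(b)

Fix $U$ satisfying Theorem 1(a), (4.2), Lemma 6 and Proposition 7. Take $x_0=0$. Let $Q=\Omega$, or let $Q$ be the centred period cube if $\Omega=\mathbb T^3$. We identify fields on $\Omega$ with fields on $Q$ extended by zero. Fix $\rho>0$ with $\overline{B_{3\rho}}\subset Q$.

### 5.1 Comparing the Stokes flows

Let $S(t)$ be the Stokes semigroup on $\Omega$ and $\mathbb P_\Omega$ the Helmholtz projection. For $t\le1$, the operators $S(t)$ are uniformly bounded on $X(\Omega)$, and
$$\|S(t)\mathbb P_\Omega\operatorname{div}F\|\le Ct^{\sigma-1}\|F\|_{p/2}.$$
For bounded domains this is the dual of the usual gradient estimate [GM]. Define
$$\mathcal E_tF=1_Q\big(-S(t)\mathbb P_\Omega\operatorname{div}(F|_Q)-K_t*F\big),\qquad \mathcal H_t\varphi=1_Q\big(S(t)\varphi-e^{t\Delta}\varphi\big).$$
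Both vanish when $\Omega=\mathbb R^3$.

**Lemma 8.** *For $0<t\le1$, $F\in L^{p/2}(\mathbb R^3)$ and solenoidal $\varphi\in C_c^\infty(B_\rho)$,*
$$\|\mathcal E_tF\|\le Ct^{\sigma-1}\|F\|_{L^{p/2}(|x|>\rho)}+C\|F\|_{p/2},\qquad \|\mathcal H_t\varphi\|\le C\|\varphi\|_1 .$$

*Proof.* The semigroup bounds handle the part of $F$ outside $B_\rho$. By density we may therefore assume $F\in C_c^\infty(B_\rho)$. Let $(b,m)$ be either $(-\operatorname{div}F,\|F\|_1)$ or $(\varphi,\|\varphi\|_1)$, and put $k(t)=e^{t\Delta}\mathbb Pb$.

For $|x|\ge2\rho$, the field $k$ and each of its derivatives are $O(m|x|^{-4})$, uniformly for $t\le1$. Also $\mathbb Pb=b-\nabla\pi$, where $\pi=O(m)$ on the annulus $\mathcal A=\{2\rho<|x|<3\rho\}$.

Take $\chi\in C_c^\infty(B_{3\rho})$ equal to $1$ near $\overline{B_{2\rho}}$. Since $\int\nabla\chi\cdot k=0$, we can use Bogovskii's right inverse of the divergence on $\mathcal A$ to define
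$$\tilde k=\chi k-\operatorname{Bog}(\nabla\chi\cdot k).$$
This field is smooth, solenoidal and compactly supported in $Q$. Both $\tilde k-k$ and $(\partial_t-\Delta)\tilde k$ are $O(m)$ in $L^p$. So is
$$\mathbb P_\Omega b-\tilde k(0)=\mathbb P_\Omega\big(-\pi\nabla\chi+\operatorname{Bog}(\nabla\chi\cdot k(0))\big).$$
Duhamel's formula on $\Omega$ gives $\|S(t)\mathbb P_\Omega b-\tilde k(t)\|\le Cm$, and the lemma follows. ∎

Let $\mathcal E^L,\mathcal H^L$ be the corresponding operators for the dilated domain $L\Omega$, where $L\ge1$. By scaling, for $t\le1$ and $\operatorname{supp}\varphi\subset B_{\rho L}$,
$$\|\mathcal E^L_tF\|\le Ct^{\sigma-1}\|F\|_{L^{p/2}(|x|>\rho L)}+CL^{2\sigma-2}\|F\|_{p/2},\qquad \|\mathcal H_t^L\varphi\|\le CL^{3/p-3}\|\varphi\|_1. \tag{5.1}$$

### 5.2 The fixed point

Rescale $\Omega\times[0,T)$ to $L\Omega\times[-1,0)$. Let $\ell$ be the Stokes solution there with the rescaled datum $a$ and force $g$, extended by zero. By (1.2), $\|\ell\|_{\mathcal C}\le C\delta_0$.

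Given $\eta\in(0,1)$, choose a linear map $J$ from $\operatorname{span}(U(-1),Y)$ into the solenoidal $C_c^\infty$ fields such that $\|Jb-b\|\le\eta\|b\|$. This is possible by density, because the span is finite-dimensional. For large $L$, every field in the range of $J$ is supported in $B_{\rho L}$.

Let $h\in\mathcal C$ with $\|h\|_{\mathcal C}\le\delta\le1$, and let $(e,w)$ be given by Proposition 7. Put
$$\varphi=J(U(-1)+e),\qquad y=U+w .$$
All these $\varphi$ lie in a fixed closed ball $\mathcal K$ in the range of $J$. Define
$$\Phi(h)=e^{(t+1)\Delta}\big(\varphi-U(-1)-e\big)+\mathcal B(w\otimes w)+\mathcal H^L_{t+1}\varphi+\int_{-1}^t\mathcal E^L_{t-s}(y\otimes y)\,ds+\ell .$$
Each term is continuous in time with values in $L^p$. We estimate the size in $\mathcal C$, and the Lipschitz constant in $h$, of the first four terms.

* For the first term, both are at most $C\eta$.
* For the second, the size is at most $C\delta^2$ and the Lipschitz constant at most $C\delta$. This follows from (2.1), (2.3), (4.5) and $2\beta<\sigma$.
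* For the third, both tend to zero as $L\to\infty$ with $J$ fixed.
* For the fourth, put $\eta_L=\sup_{-1\le t<0}|t|^\beta\|U(t)\|_{L^p(|x|>\rho L)}$. Then $\eta_L\to0$: use Lemma 6 near $t=0$, and continuity of $U$ on compact time intervals. The first part of the bound (5.1) contributes size $C(\eta_L+\delta)^2$ and Lipschitz constant $C(\eta_L+\delta)$. The second part contributes $O(L^{2\sigma-2})$ to both, since $\|y(s)\|\le C|s|^{-\sigma-\varepsilon}$ and we can take $2\sigma+2\varepsilon<1$.

Choose $\delta$ small, then $\eta$ and $\delta_0$ small compared with $\delta$, and then $L_0$ large. For $L\ge L_0$, the map $\Phi$ is a contraction of the $\delta$-ball of $\mathcal C$. Its fixed point depends continuously on $\ell$, so $\varphi$ depends continuously on $(a,g)$.

At the fixed point, add (4.4) to the mild equation for $U$. The result is
$$y=e^{(t+1)\Delta}\varphi+\mathcal H^L_{t+1}\varphi+\int_{-1}^t\Big(K_{t-s}*(y\otimes y)+\mathcal E^L_{t-s}(y\otimes y)\Big)ds+\ell .$$
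Restricted to $LQ$, this is exactly the mild Navier–Stokes equation on $L\Omega$. Scaling back gives the solution $v$, and (4.5) gives (1.3).

Since $\beta q<1$, the error in (1.3) belongs to $L^q(0,T;L^p)$. By Lemma 6, so does the restriction of $v$ to the complement of any neighbourhood of $x_0$. By part (a) and Minkowski's inequality, the Serrin integral of $v$ over any such neighbourhood is asymptotic to $\Lambda|\log(T-t)|$. In particular $v$ is unbounded near $(x_0,T)$. ∎

### 5.3 Proof of Corollary 2

We may assume $s\ge0$. Uniformly for $\varphi\in\mathcal K$,
$$\|\varphi^L\|_{L^r}\le CL^{1-3/r},\qquad \|\varphi^L\|_{H^s}\le CL^{s-1/2}.$$
Part 1 follows by taking $L$ large.

For part 2, let $a$ be smooth and take $L$ so large that $\|a\|\le\delta_0L^{2\sigma}/2$. For $\kappa\in\mathcal K$, let $R(\kappa)$ be the Fourier truncation of $a+\kappa^L$ at a fixed high order. As the order grows, $R(\kappa)-\kappa^L\to a$ in $L^p$, uniformly in $\kappa$. So for a high enough order,
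$$\kappa\mapsto\varphi\big(R(\kappa)-\kappa^L,0\big) \tag{5.2}$$
is a continuous map of $\mathcal K$ into itself. By Brouwer's theorem it has a fixed point $\kappa$. Then $R(\kappa)$ is one of the blow-up data of Theorem 1. It is arbitrarily close to $a$ in $L^2$ when $L$ and the order are large.

For part 3, apply Theorem 1 to $a/\nu$ with $L=C\nu^{-1/(2\sigma)}$. The field $\nu v(x,\nu t)$ solves the equations with viscosity $\nu$ and datum $a+\nu\varphi^L$. Finally, $\|\nu\varphi^L\|_{H^s}\le CL^{s-1/2-2\sigma}\to0$. ∎

## 6. Proof of Theorem 3

We need approximate controllability with continuous dependence on a parameter. Results of this kind are due to [AS, Sh]; we include a proof of the form we use.

Let $\mathcal D$ be the space of smooth solenoidal fields of mean zero on $\mathbb T^3$, with the $C^\infty$ topology. Let $\mathcal D_0$ be the subspace with frequencies $0<|k|\le2$. Write $\mathcal N(v,w)=\mathbb P(v\cdot\nabla w)$. A *control family* is a continuous map $\mathcal K\to C_c^\infty((0,\tau);\mathcal D_0)$, and $\tau$ is its duration.

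Call $b\in\mathcal D$ *reachable* if the following holds for all continuous maps $a:\mathcal K\to\mathcal D$ and $\lambda:\mathcal K\to[0,\infty)$. There are control families of arbitrarily short duration that steer $a(\kappa)$, through smooth solutions, arbitrarily close to $a(\kappa)+\lambda(\kappa)b$, uniformly in $\kappa$.

End states depend continuously on $\kappa$, so control families can be concatenated. Hence the reachable fields form a convex cone.

**Lemma 9.** *Every trigonometric polynomial in $\mathcal D$ is reachable.*

*Proof.* **Step 1: two short-time limits.** First, let $b\in\mathcal D_0$, and take $\phi\in C_c^\infty((0,1))$ with $\int\phi=1$. Start from $a$ and apply the force $\delta^{-1}\lambda\phi(t/\delta)b$. If $u$ is the solution, then $v(s)=u(\delta s)$ satisfies
$$\partial_sv=\lambda\phi(s)b+\delta\big(\Delta v-\mathcal N(v,v)\big).$$
Second, let $\xi\in\mathcal D$ and let $u$ be the unforced solution with datum $a+\delta^{-1/2}\xi$. Then $v(s)=u(\delta s)-\delta^{-1/2}\xi$ satisfies
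$$\partial_sv=-\mathcal N(\xi,\xi)+\delta^{1/2}\big(\Delta\xi-\mathcal N(\xi,v)-\mathcal N(v,\xi)\big)+\delta\big(\Delta v-\mathcal N(v,v)\big).$$
In both cases $v(0)=a$, and the $H^j$ energy estimate for $j\ge3$ gives
$$\frac d{ds}\|v\|_{H^j}\le C\big(1+\delta^{1/2}\|v\|_{H^j}+\delta\|v\|_{H^j}^2\big).$$
For small $\delta$, the solution is therefore bounded in $H^j$ on $[0,1]$. The equations then show that, as $\delta\to0$, $v(1)$ tends in $\mathcal D$ to $a+\lambda b$ in the first case and to $a-\mathcal N(\xi,\xi)$ in the second. The convergence is uniform over compact sets of data.

The first limit shows that every element of $\mathcal D_0$ is reachable.

The second shows that if $\pm\zeta$ are reachable, then so is $-\mathcal N(\zeta,\zeta)$. Indeed, put $\xi=\sqrt{\lambda(\kappa)}\,\zeta$ and fix a small $\delta$. Approximately add $\delta^{-1/2}\xi$, let the fluid flow freely for time $\delta$, and approximately subtract $\delta^{-1/2}\xi$. The free flow is continuous near the compact set of data involved, so the errors can be made arbitrarily small.

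**Step 2: generating all frequencies.** Let $\mathcal G$ be the linear space of those $b$ for which $\pm b$ are reachable. Let $\mathcal W_k$ be the space of real solenoidal fields with frequencies $\pm k$.

For $\zeta\in\mathcal W_k$ we have $\mathcal N(\zeta,\zeta)=0$. Suppose that $\mathcal W_k,\mathcal W_l\subset\mathcal G$. Applying Step 1 to $\zeta\pm\zeta'$ shows that $\mathcal N(\zeta,\zeta')+\mathcal N(\zeta',\zeta)\in\mathcal G$ for all $\zeta\in\mathcal W_k$ and $\zeta'\in\mathcal W_l$. The complexification of $\mathcal G$ therefore contains
$$\mathbb P\Big(\big[(\alpha\cdot l)\alpha'+(\alpha'\cdot k)\alpha\big]e^{i(k+l)\cdot x}\Big)\qquad(\alpha\perp k,\ \alpha'\perp l).$$

Assume that $n=k\times l\ne0$ and $|k|\ne|l|$. The choice $\alpha=n\times k$, $\alpha'=n$ gives the polarisation $n$. The choice $\alpha=n\times k$, $\alpha'=n\times l$ gives $|n|^2\,n\times(l-k)$, whose inner product with $n\times(k+l)$ is $|n|^4(|l|^2-|k|^2)\ne0$. We obtain both polarisations, so $\mathcal W_{k+l}\subset\mathcal G$.

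Now induct on $j=|m_1|+|m_2|+|m_3|$ for the frequency $m$. The cases $j\le2$ lie in $\mathcal D_0$. Let $j\ge3$.

* If $m$ has at least two nonzero coordinates, choose $i$ with $m_i\ne0$, and take $l=\operatorname{sgn}(m_i)\mathbf e_i$ and $k=m-l$.
* Otherwise, up to symmetry, $m=j\mathbf e_1$. Take $l=\mathbf e_1-\mathbf e_2$ and $k=(j-1)\mathbf e_1+\mathbf e_2$, which is covered by the first case.

In both cases $k\times l\neq0$ and $|k|\ne|l|$. ∎

*Proof of Theorem 3.* Fix $L\ge L_0$ with $T_1:=T-L^{-2}>0$. The fields $\kappa^L$, $\kappa\in\mathcal K$, belong to $\mathcal D$. They are uniformly approximated by finite sums $\sum_i\lambda_i(\kappa)b_i$, where the $b_i\in\mathcal D$ are trigonometric polynomials and the $\lambda_i\ge0$ are continuous.

By Lemma 9, there is a control family $g_\kappa$, supported in $(0,T_1)$, that steers the state of rest to a state $R(\kappa)$ at time $T_1$ with
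$$\|R(\kappa)-\kappa^L\|\le\delta_0L^{2\sigma}/2 .$$
The fluid simply stays at rest until the controls begin. With this $R$, the map (5.2) has a fixed point $\kappa$. By Theorem 1, the unforced solution starting from $R(\kappa)$ at time $T_1$ is smooth before time $T$ and singular at $(x_0,T)$. The force $g_\kappa$ proves the first assertion.

For the second, replace each $g_\kappa$ by its Bernstein polynomial $\tilde g_\kappa$ on $[0,T]$, of a common high degree. The approximation is uniform in $t$ and $\kappa$, and $\tilde g_\kappa$ is continuous in $\kappa$. By continuous dependence, the corresponding solutions exist up to time $T_1$, with end states $\tilde R(\kappa)$ uniformly close to $R(\kappa)$. The pair
$$\big(\tilde R(\kappa)-\kappa^L,\ \tilde g_\kappa(T_1+\cdot)\big)$$
therefore satisfies (1.2) on the remaining interval of length $L^{-2}$. Compose this pair with $\varphi$ and apply Brouwer's theorem as before. ∎
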